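\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\SSu}{\mathrm{SS}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\muhom}{\mu hom}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}

\title{Microlocal trace formalism for motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

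\begin{document}

\begin{abstract}
We construct singular supports and characteristic cycles in any motivic six functor formalism. For a constructible motivic spectrum on a smooth variety of dimension $n$, with the exponential characteristic inverted, the singular support has dimension at most $n$. The characteristic cycle has quadratic forms as multiplicities, commutes with proper pushforward, computes the quadratic Euler characteristic, and refines the cycle of Saito. In contrast with \'etale sheaves, components of dimension less than $n$ do occur with finite coefficients. Excluding them with rational coefficients would imply that all smooth hypersurfaces over $\overline{\Q}$ have finite-dimensional motives.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a smooth variety of dimension $n$ over a perfect field $k$, and let $F$ be a constructible \'etale complex on $X$. Beilinson \cite{Be} attached to $F$ a closed conical subset $\SSu(F)\subset T^*X$ of pure dimension $n$, and Saito \cite{Sa1} attached to it a cycle $\CC(F)$ supported on this set. They record the ramification of $F$, and the cycle computes its Euler characteristic. For a proper morphism $f$, Saito \cite{Sa2} conjectured the identity
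\begin{equation}\label{push}
 \CC(f_*F)=f_!\CC(F)
\end{equation}
in the Chow group of the expected support. Abe \cite{Ab2} proved it up to $p$-torsion. The trace formalism of \cite{Ab1} was made for this purpose: it carries cycles into motivic Borel--Moore homology. In that work motives receive the invariants, while the objects being measured are \'etale sheaves. The aim of this paper is to construct $\SSu$ and $\CC$ for motives themselves.

Let $e$ be the exponential characteristic of $k$, and let $M\in\SH(X)[1/e]$ be a constructible motivic spectrum. We show that $M$ has a singular support in the sense of Beilinson, of dimension at most $n$. We construct a class $\CC(M)$ supported on it, and this class yields a Chow--Witt cycle. It satisfies \eqref{push}, and for proper $X$ it satisfies the index formula
\[
 \chi(X,M)=\deg\bigl(0^*\CC(M)\bigr)\quad\text{in }\mathrm{GW}(k)[1/e],
\]
where $0$ is the zero section. For Voevodsky motives in positive characteristic, it agrees with Saito's cycle of the \'etale realization. The construction and the formula \eqref{push} work in any motivic six functor formalism, and for universally locally acyclic objects over a regular base, which may have mixed characteristic.

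For \'etale sheaves the theory rests on perverse sheaves and Swan conductors. Neither is available for motives, and a realization functor is not known to see all of $M$. We therefore follow the method of Kashiwara and Schapira \cite{KS}, who obtain both invariants from an object $\muhom(M,M)$ on $T^*X$. The singular support is its support, and the characteristic cycle is the trace of the identity. For \'etale sheaves in positive characteristic this approach was taken up recently by Saito \cite{Sa3}. Saito, Xiong and Yang \cite{SXY} then proved that it recovers Beilinson's singular support and the cohomology class of Saito's cycle. We claim nothing new for \'etale sheaves over a field. For motives, the closest results known to us are those of Jin and Yang \cite{JY1,JY2}. They construct characteristic classes on $X$ and prove a quadratic Grothendieck--Ogg--Shafarevich formula, but they do not work on $T^*X$.

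Our definition of $\muhom$ is short. Let $h$ be the universal function on $X\times X$ that vanishes on the diagonal $\delta$, and let $j\colon\Gm\hookrightarrow\A^1$ be the inclusion. Then
\[
 \delta^!\bigl((DM\boxtimes M)\otimes h^*j_*\one\bigr)
\]
depends only on the derivative of $h$, and so it descends to $T^*X$. For a single function $h=g(y)-g(x)$, this construction is essentially the one behind the non-acyclicity classes of Yang and Zhao \cite{YZ}. The idea of obtaining microlocalization from the vanishing cycles of a universal function comes from complex geometry; see \cite[\S8.6]{KS} and \cite{Kin}. The key point is that the identity of $M$ dies in this object only if $M$ is locally acyclic for $g$. This makes the existence of the singular support a consequence of duality, with no prior theory to compare with.

It is natural to ask whether $\SSu(M)$ has pure dimension $n$, as in Beilinson's theorem. The answer is no. We give a motive with $\mathbb{F}_2$-coefficients on the plane whose singular support has a line as a component. Thus the involutivity theorem of \cite{KS} fails for motives, even in characteristic zero. With rational coefficients we do not settle the question. We show that a positive answer, for the plane alone, would imply the finite-dimensionality of the Chow motive of every smooth hypersurface over $\overline{\Q}$.

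The paper is arranged as follows. Section~\ref{sec:review} recalls the six functors and local acyclicity. Section~\ref{sec:main} states the results and proves the criterion on which they rest. The singular support is constructed in Section~\ref{sec:ss}, and the characteristic cycle in Section~\ref{sec:cc}. Section~\ref{sec:dim} contains the dimension bound and the comparison with Saito's cycle. Section~\ref{sec:small} treats components of small dimension.

\subsection*{Notation and conventions}
We fix a regular separated noetherian scheme $S$ of finite dimension. Schemes are separated and of finite type over $S$. Products, smoothness and cotangent bundles are relative to $S$ unless another base is indicated. We often omit pullback functors from the notation. For a closed subset $Z\subset Y$, we write $\one_Z$ also for the pushforward of the unit to $Y$, and we put $H^0_Z(Y,A):=\Hom(\one_Z,A)$.

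\section{Review of six functors and local acyclicity}\label{sec:review}

\subsection{}\label{coeff}
We fix a \emph{coefficient system} $\D$ in the sense of \cite{DG}. This is a contravariant functor from schemes to presentably symmetric monoidal stable $\infty$-categories. It satisfies smooth base change, the smooth projection formula, localization, $\A^1$-invariance and Tate stability. By \cite{Ay1,CD1} it carries the six functors, with base change, projection formula, Zariski descent and relative purity. A morphism of coefficient systems commutes with $\otimes$, $f^*$, $f_!$ and the purity isomorphisms. Examples are $\SH$, modules over an $\mathbb{E}_\infty$-ring in $\SH(S)$, and \'etale sheaves with finite coefficients prime to the characteristic.

We write $\langle c\rangle$ for the twist by the Thom object of the trivial bundle of rank $c$. For $f\colon W\to B$, we put $K_{W/B}:=f^!\one$ and $D_{W/B}:=\sHom(-,K_{W/B})$. We omit $B$ if $B=S$. If $X$ is smooth, then $K_X$ is the Thom object of the tangent bundle.

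By the \emph{geometric case} we mean the following. The base is $S=\mathrm{Spec}(k)$ for a field $k$ of exponential characteristic $e$, and $\D$ consists of the modules over an $\mathbb{E}_\infty$-ring $R\in\SH(k)[1/e]$. The compact objects are then called \emph{constructible}. When $R$ is the motivic Eilenberg--MacLane spectrum of a ring $\Lambda$, we write $\DM(-,\Lambda)$ for $\D$.

\subsection{}\label{ula}
Let $f\colon W\to B$ be a morphism with diagonal $\delta$, and let $P\in\D(W)$. We say that $P$ is \emph{universally locally acyclic} (ULA) over $B$ if the canonical map
\[
 \alpha_P\colon D_{W/B}P\boxtimes_BP\longrightarrow\sHom(\pr_1^*P,\pr_2^!P)
\]
is an isomorphism. For $W=B$ this means that $P$ is dualizable. For constructible \'etale complexes of finite Tor-dimension it is the usual notion \cite[Theorem~2.16]{LZ}. The following properties are formal. See \cite[\S\S1--2]{LZ}, or \cite[\S4.4]{HM}, where such objects are called suave.
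\begin{enumerate}[label=(U\arabic*)]
\item ULA objects form a thick subcategory, and the condition is Zariski local on $W$. It is preserved by base change in $B$, smooth pullback in $W$, proper pushforward over $B$, tensoring with dualizable objects, and morphisms of coefficient systems. If $B\to B'$ is smooth, then ULA over $B$ implies ULA over $B'$. The converse holds if $B\to B'$ is \'etale.
\item If $P$ is ULA, then $P\otimes f^*A\simeq\sHom(D_{W/B}P,f^!A)$ for every $A\in\D(B)$. Hence, if the $!$-restriction of $A$ to a closed subset $B_0$ vanishes, so does the $!$-restriction of $P\otimes f^*A$ to $f^{-1}(B_0)$.
\item The identity of $P$ defines a map $\delta_*\one\to\sHom(\pr_1^*P,\pr_2^!P)$. If this map lifts along $\alpha_P$, then $P$ is ULA, because the lift is a coevaluation (see the proof of \cite[Lemma~1.4]{LZ}).
\item If $P$ is ULA, put $H_P:=D_{W/B}P\boxtimes_BP$. We have maps
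\[
 \coev\colon\delta_*\one\to H_P,\qquad \ev\colon H_P\to\delta_*K_{W/B}.
\]
They are compatible with base change, with morphisms of coefficient systems, and, near the diagonal, with \'etale pullback. Let $\varphi\colon W\to W'$ be proper over $B$. Then $H_{\varphi_*P}\simeq(\varphi\times\varphi)_*H_P$. The two maps for $\varphi_*P$ are the pushforwards of those for $P$, composed with $\one\to\varphi_*\one$ and with $\varphi_*K_{W/B}\to K_{W'/B}$ respectively \cite[\S1.3]{LZ}.
\end{enumerate}

\subsection{}\label{kill}
A dualizable factor that vanishes on the bad locus restores local acyclicity.

\begin{lem*}
Let $W\to B$ be a morphism, $Z\subset W$ a closed subset, and $P,Q\in\D(W)$. Assume that $P$ is dualizable, that $P|_Z=0$, and that $Q|_{W\setminus Z}$ is ULA over $B$. Then $P\otimes Q$ is ULA over $B$.
\end{lem*}
\begin{proof}
We have $\alpha_{P\otimes Q}=\alpha_Q\otimes(P^\vee\boxtimes_BP)$. The cone of $\alpha_Q$ vanishes on $(W\setminus Z)\times_B(W\setminus Z)$, and $P^\vee\boxtimes_BP$ vanishes on the complement. By localization their tensor product is zero.
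\end{proof}

\subsection{}\label{supp}
The \emph{support} $\Supp(A)$ of $A\in\D(B)$ is the complement of the largest open subset on which $A$ vanishes. Pullback along a smooth surjection need not be conservative for motives. The following case, which uses a familiar argument of Morel, will be enough.

\begin{lem*}
Let $a\colon V\to B$ be an open subscheme of a vector bundle over $B$. Then $\Supp(a^*A)=a^{-1}\Supp(A)$ for every $A\in\D(B)$.
\end{lem*}
\begin{proof}
We must show that $A=0$ if $V\subset\A^r_B$ surjects onto $B$ and $a^*A=0$. By induction we may assume $r=1$. By localization and noetherian induction, we may assume that $Z:=\A^1_B\setminus V$ is finite over $B$, hence closed in $\PP^1_B$. Write $[U]\in\D(B)$ for the homological object of a smooth $B$-scheme $U$. The map
\[
 \one\simeq[\A^1]\longrightarrow[\A^1]/[V]\simeq[\PP^1]/[\PP^1\setminus Z]
\]
is zero, since the sections $0$ and $\infty$ of $\PP^1$ are connected by a chain of $\A^1$-homotopies. It becomes an isomorphism after tensoring with $A$, since $[V]\otimes A=a_\sharp a^*A=0$. Thus $A=0$.
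\end{proof}

\subsection{}\label{generic}
We also need the motivic form of generic local acyclicity.

\begin{lem*}
In the geometric case, let $W\to B$ be a morphism with $B$ integral, and let $P\in\D(W)$ be constructible. Then $P$ is ULA over a dense open subset of $B$.
\end{lem*}
\begin{proof}
By (U1) we may assume that $\D=\SH[1/e]$. Let $K$ be the perfect closure of $k(B)$. The constructible objects on $W_K$ form the thick subcategory generated by the twists of the objects $f_*\one$, with $f\colon Y\to W_K$ proper and $Y$ smooth over $K$ (\cite[\S2.4]{BD}, \cite[\S3.1]{EK}). We now use continuity. After shrinking $B$, there is a finite universal homeomorphism $B'\to B$ such that $P_{B'}$ is built from such objects with $Y$ smooth over $B'$. So $P_{B'}$ is ULA over $B'$ by (U1). Pullback along a universal homeomorphism is an equivalence on $\SH[1/e]$ by \cite[Theorem~2.1.1]{EK}, and it commutes with $\otimes$, $f^*$ and $f_!$. Hence $P$ is ULA over $B$.
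\end{proof}

\section{Main results and a criterion for local acyclicity}\label{sec:main}

\subsection{}\label{testpair}
Let $X$ be smooth, and let $C\subset T^*X$ be a closed conical subset. We follow the definitions of \cite{Be}. A pair $X\xleftarrow{\varphi}U\xrightarrow{g}Y$ of morphisms of smooth schemes is \emph{$C$-transversal} if, at every geometric point $u$ of $U$,
\[
 \xi\in C_{\varphi(u)},\quad\eta\in T^*_{g(u)}Y,\quad d\varphi(\xi)=dg(\eta)\qquad\Longrightarrow\qquad\xi=0,\ \eta=0.
\]
An object $M\in\D(X)$ is \emph{micro-supported on $C$} if $\varphi^*M$ is ULA over $Y$ for every such pair.

Let $f\colon X\to Y$ be a proper morphism of smooth schemes. Consider
\[
 T^*X\xleftarrow{\ df\ }X\times_YT^*Y\xrightarrow{\ \pr\ }T^*Y,
\]
and put $f_\circ C:=\pr(df^{-1}C)$. Pullback along $df$, followed by pushforward along $\pr$ by means of $f_*K_X\to K_Y$, defines
\[
 f_!\colon H^0_C(T^*X,K_X)\longrightarrow H^0_{f_\circ C}(T^*Y,K_Y).
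\]

\subsection{}\label{thmA}
The first theorem holds for every coefficient system.

\begin{thm*}
Let $X$ be smooth, and let $M\in\D(X)$ be ULA over $S$.
\begin{enumerate}
\item There is a smallest closed conical subset $\SSu(M)\subset T^*X$ on which $M$ is micro-supported. It is the support of an object $\muhom(M,M)\in\D(T^*X)$.
\item There is a canonical class $\CC(M)\in H^0_C(T^*X,K_X)$ for every closed conical $C\supset\SSu(M)$, compatible with enlarging $C$. It is additive in exact triangles. The condition $\SSu(M)\subset C$ and the class $\CC(M)$ are preserved by \'etale pullback, by base change to a regular $S$-scheme, and by morphisms of coefficient systems.
\item If $L$ is dualizable, then $\CC(L\otimes M)=\chi(L)\cdot\CC(M)$. The set $\SSu(\one_X)$ lies in the zero section, and $\CC(\one_X)$ is a Thom class, that is, it is adjoint to an isomorphism $\one\simeq0^!K_X$.
\item Let $f\colon X\to Y$ be proper with $Y$ smooth, and let $C\supset\SSu(M)$. Then $\SSu(f_*M)\subset f_\circ C$, and
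\[
 \CC(f_*M)=f_!\CC(M)\quad\text{in }H^0_{f_\circ C}(T^*Y,K_Y).
\]
\item If $f\colon X\to S$ is proper, then $\chi(f_*M)=\deg(0^*\CC(M))$ in $\mathrm{End}(\one_S)$. Here $\deg$ is induced by $f_*K_X\to\one$.
\end{enumerate}
\end{thm*}

The proof occupies Sections~\ref{sec:ss} and~\ref{sec:cc}.

\subsection{}\label{thmB}
Over a field, the theorem applies to all constructible motives, and the class $\CC(M)$ gives an actual cycle.

\begin{thm*}
In the geometric case, let $X$ be smooth of dimension $n$, and let $M\in\D(X)$ be constructible.
\begin{enumerate}
\item The object $M$ is ULA over $k$, and $\dim\SSu(M)\leq n$.
\item Assume that $k$ is algebraically closed of characteristic $p>0$, and that $\D=\DM(-,\Z[1/p])$. Let $F$ be the \'etale realization of $M$ modulo a prime $\ell\neq p$. Then $\SSu(F)\subset\SSu(M)$, and the cycle $\CC(M)\in\mathrm{CH}_n(\SSu(M))[1/p]$ equals Saito's characteristic cycle of $F$.
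\end{enumerate}
\end{thm*}

\subsection{}\label{thmC}
The inequality in Theorem~\ref{thmB} cannot be improved to pure dimension $n$.

\begin{thm*}\leavevmode
\begin{enumerate}
\item Let $k$ be algebraically closed of characteristic different from $2$. There is a constructible object of $\DM(\A^2_k,\mathbb{F}_2)$ whose singular support has an irreducible component of dimension one.
\item Put $K:=\overline{\Q}(\lambda)$. Assume that no constructible object of $\DM(\A^2_K,\Q)$ has this property. Then a dualizable rational motive on a smooth connected curve over $\overline{\Q}$ that vanishes at one closed point vanishes at all closed points. Consequently, the Chow motive of every smooth projective hypersurface over $\overline{\Q}$ is finite-dimensional in the sense of \cite{Ki}.
\end{enumerate}
\end{thm*}

\subsection{}\label{remarks}
We add some comments on the statements.

\begin{rem*}\leavevmode
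\begin{enumerate}
\item For $\DM(-,\Lambda)$ over a field, we have $H^0_C(T^*X,K_X)=\mathrm{CH}_n(C)\otimes\Lambda$, and Theorem~\ref{thmA}(4) is the motivic form of \eqref{push}. Moreover $\CC(\one_X)=(-1)^n[T^*_XX]$. Indeed, by \'etale pullback the coefficient depends only on $n$, and the index formula on $\PP^n$ determines it.
\item Let $k$ be perfect and $\D=\SH[1/e]$. The map from the sphere to its zeroth homotopy module $\mathbf{K}^{\mathrm{MW}}_*$ sends $\CC(M)$ to the Chow--Witt group $\widetilde{\mathrm{CH}}{}^n_C(T^*X,\omega_X)[1/e]$ (see \cite{Mo,DJK}). Take $C=\SSu(M)$, so that $\dim C\leq n$. Then this class is a cycle $\sum m_a[C_a]$, where $m_a$ lies in a twisted Grothendieck--Witt group of $k(C_a)$ with $e$ inverted. The index formula takes place in $\mathrm{GW}(k)[1/e]$.
\item Theorem~\ref{thmA} does not require any prime to be inverted. For \'etale sheaves over a base, it gives a relative singular support for every ULA complex. Such a support was constructed generically on the base in \cite{HY}.
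\item We do not treat the behaviour of $\CC$ under general non-characteristic pullback.
\end{enumerate}
\end{rem*}

\subsection{}\label{kernel}
Let $j\colon\A^c\setminus0\hookrightarrow\A^c$ be the inclusion. Put $\J_c:=j_*\one$ and $\J:=\J_1$. By relative purity there is an exact triangle
\[
 0_*\one\langle-c\rangle\longrightarrow\one\longrightarrow\J_c,
\]
and the $!$-restriction of $A\boxtimes\J_c$ to $T\times0$ vanishes for every $T$ and $A\in\D(T)$. The triangle also shows that $\J_c$ is preserved by base change and by morphisms of coefficient systems.

Let $a\colon\A^1\to S$ be the projection. The triangle gives $a_!\J=0$ and $a_*\J\simeq0^*\J$. We denote the latter commutative algebra by $\mathcal{A}$. It is the cohomology of $\Gm$, so evaluation at $1\in\Gm$ is a map of algebras $\rho\colon\mathcal{A}\to\one$. We also regard $\rho$ as a map $\J\to0_*\one$.

\begin{lem*}\leavevmode
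\begin{enumerate}
\item Let $(t,h)\colon W\to T\times\A^1$ be a morphism, let $P\in\D(W)$ be ULA over $T\times\A^1$, and let $A\in\D(T)$. Then the $!$-restriction of $P\otimes t^*A\otimes h^*\J$ to $h^{-1}(0)$ vanishes.
\item If moreover $P$ vanishes where $h\neq0$, then $P=0$.
\item On a smooth scheme over a perfect field, a dualizable object that vanishes on a dense open subset is zero.
\end{enumerate}
\end{lem*}
\begin{proof}
Claim (1) follows from (U2). In (2), take $A=\one$. The restriction in (1) is then $P\otimes\mathcal{A}$, which has $P$ as a retract. For (3), suppose that the support is not empty. Near one of its generic points, it lies in the zero locus of a smooth function $h$. Then (2) shows that the object vanishes near this point, a contradiction.
\end{proof}

\subsection{}\label{criterion}
The next criterion is a converse to the lemma, and it is the basis of the whole construction. Its hypothesis asks only for one morphism to vanish. This condition is preserved by arbitrary pullback, unlike the vanishing of a $!$-restriction.

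\begin{prop*}
Let $M\in\D(U)$ be ULA over $T$, and let $g\colon U\to\A^c$ be a morphism. Put $h(x,y):=g(y)-g(x)$ on $U\times_TU$. If the composite
\[
 \delta_*\one\xrightarrow{\ \coev\ }H_M\longrightarrow H_M\otimes h^*\J_c
\]
is zero, then $M$ is ULA over $T\times\A^c$.
\end{prop*}
\begin{proof}
Put $B:=T\times\A^c$. The inclusion $i$ of $h^{-1}(0)$ is the map $U\times_BU\to U\times_TU$. By the triangle of \S\ref{kernel}, the hypothesis says that $\coev$ lifts along $i_*i^*H_M\langle-c\rangle\to H_M$, or equivalently along the adjoint map
\begin{equation}\label{purity}
 i^*H_M\langle-c\rangle\longrightarrow i^!H_M.
\end{equation}
Relative purity for the graph $U\to U\times_TB$ gives $K_{U/T}\langle-c\rangle\simeq K_{U/B}$. So the source of \eqref{purity} is $D_{U/B}M\boxtimes_BM$. Since $M$ is ULA over $T$, the target is $\sHom(\pr_1^*M,\pr_2^!M)$ on $U\times_BU$, and $\coev$ corresponds to the identity of $M$.

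Under these identifications \eqref{purity} is the map $\alpha_M$ for $U/B$. Indeed, both are adjoint to the evaluation $D_{U/B}M\otimes M\to K_{U/B}$ on the first factor, followed by the base change to $U$ of the counit of $K_{U/B}$ along $U\to B$. We conclude by (U3).
\end{proof}

\section{Construction of the singular support}\label{sec:ss}

Throughout this section and the next, $X$ is smooth of relative dimension $n$.

\subsection{}\label{phase}
Let $I$ be the ideal of the diagonal of $X\times X$. We identify $I/I^2$ with $\Omega_X$ by sending $g(y)-g(x)$ to $dg$. A \emph{phase} is a locally free sheaf $\E$ of finite rank on an open neighbourhood of the diagonal, together with a linear map $\E\to I$. Nothing below changes when the neighbourhood is shrunk. A phase is \emph{complete} if $\E\to I$ is surjective. Complete phases exist on all of $X\times X$, because a regular separated noetherian scheme has the resolution property.

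Let $E$ be the vector bundle whose sections are those of $\E$, and let $\delta\colon E_\Delta\hookrightarrow E$ be its part over the diagonal. The map $\E\to I$ defines
\[
 h\colon E\to\A^1,\qquad q\colon E_\Delta\to T^*X.
\]
The function $h$ vanishes on $E_\Delta$, and $q$ is its derivative in the second variable. For $N,M\in\D(X)$, we put
\[
 P_E(N,M):=(DN\boxtimes M)\otimes h^*\J\in\D(E),\qquad\mu_E(N,M):=\delta^!P_E(N,M).
\]

\begin{lem*}
There is an object $\muhom(N,M)\in\D(T^*X)$, unique up to isomorphism, such that $q^*\muhom(N,M)\simeq\mu_E(N,M)$ for every complete phase. Its support is conical.
\end{lem*}
\begin{proof}
For a complete phase, $q$ is a surjection of vector bundles, so $q^*$ is fully faithful. A surjection of phases $\E'\to\E$ induces a smooth morphism $E'\to E$. By smooth base change, $\mu_{E'}$ is then the pullback of $\mu_E$. Two complete phases $\E_1,\E_2$ are quotients of a third, namely of any locally free sheaf surjecting onto $\E_1\times_I\E_2$. Hence $q_*\mu_E$ is independent of $E$, and we take it as the definition.

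It remains to see that $\mu_E$ lies in the image of $q^*$, which is a local question on $X$. Locally, $\E$ has a basis whose first $n$ elements generate $I$ and whose other elements map to zero. So $\E$ surjects onto a phase for which $q$ is an isomorphism, and the claim follows.

Finally, $h$ is homogeneous and $\J$ is $\Gm$-equivariant. So the two pullbacks of $\mu_E$ to $\Gm\times E_\Delta$, along the action and along the projection, are isomorphic. The support is conical by Lemma~\ref{supp}.
\end{proof}

Now let $M$ be ULA over $S$, and write $P_E:=P_E(M,M)$. The coevaluation and the unit $\one\to\J$ give a morphism
\[
 u_E\colon\one_{E_\Delta}\longrightarrow P_E.
\]

\subsection{}\label{equiv}
Theorem~\ref{thmA}(1) follows from the next proposition, with
\[
 \SSu(M):=\Supp\,\muhom(M,M).
\]

\begin{prop*}
Let $M$ be ULA over $S$, and let $C\subset T^*X$ be closed and conical. The following are equivalent.
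\begin{enumerate}[label=(\alph*)]
\item The support of $\muhom(M,M)$ is contained in $C$.
\item Let $T$ be smooth, $U\subset T\times X$ open, and $g\colon U\to\A^1$ a function whose partial derivative $d_Xg\colon U\to T^*X$ avoids $C$. Then $M|_U$ is ULA over $T\times\A^1$.
\item For every phase $E$ and every $N\in\D(X)$, the object $\mu_E(N,M)$ vanishes outside $q^{-1}C$.
\item The object $M$ is micro-supported on $C$.
\end{enumerate}
Moreover, \textup{(a)} implies \textup{(b)} for arbitrary $T$.
\end{prop*}

\begin{proof}[Proof of the equivalence of \textup{(a)}, \textup{(b)} and \textup{(c)}]
Assume (a), and let $T$ be arbitrary. Fix a complete phase $E$. The morphism $u_E$ is zero on the open subset $E^\circ:=E\setminus q^{-1}C$, since its adjoint has target $\mu_E(M,M)$.

The function $h_g:=g(y)-g(x)$ on $U\times_TU$ vanishes on the diagonal, whose ideal is generated by $I$. So, near any point of the diagonal, $h_g$ is the image of a section of $\E$. In other words, $h_g=h\circ\sigma$ for a morphism $\sigma$ to $E$ over $X\times X$. On the diagonal we have $q\circ\sigma=d_Xg$, so $\sigma$ takes values in $E^\circ$. The morphism $\delta_*\one\to H_M\otimes h_g^*\J$ is $\sigma^*u_E$, and hence it is zero near the chosen point. It depends only on a neighbourhood of the diagonal. So, after shrinking $U$, Proposition~\ref{criterion} gives (b).

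Assume (b). Locally $\E$ is free of some rank $r$. Then $E$ is open in $T\times X$, where $T:=X\times\A^r$ contains the first factor of $X\times X$. Along $E_\Delta$ we have $d_Xh=q$. So $M$ is ULA over $T\times\A^1$ near every point of $E_\Delta\setminus q^{-1}C$. Lemma~\ref{kernel}(1), applied with $A=DN$, gives (c). Finally, (c) implies (a) because $q^*$ is fully faithful for a complete phase.
\end{proof}

\subsection{}\label{higher}
We now prove that (b) and (d) are equivalent. In (b), the pair $X\leftarrow U\to T\times\A^1$ is $C$-transversal, so (d) implies (b). For the converse, assume (b). We have to pass from one function to several. We proceed in three steps.

\emph{Step 1.} Let $U\subset X$ be open, and let $g=(g_1,\dots,g_c)\colon U\to\A^c$. Assume that $\sum\lambda_idg_i\notin C$ for all $\lambda\neq0$ at every geometric point. We claim that $M|_U$ is ULA over $\A^c$. Note that the assumption is an open condition on $U$, since $C$ is conical and $\PP^{c-1}$ is proper.

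We may assume $c\geq1$. Let $\J'$ be the direct image of $\one$ from the open subset
\[
 \{(v,\lambda)\mid\lambda\cdot v\neq0\}\subset\A^c\times\PP^{c-1}.
\]
This subset is an affine space bundle over $\A^c\setminus0$. So the direct image of $\J'$ on $\A^c$ is $\J_c$. Over each standard chart $\A^{c-1}\subset\PP^{c-1}$, the object $\J'$ is the pullback of $\J$ along the smooth function $\lambda\cdot v$.

Put $h:=g(y)-g(x)$ on $U\times U$. Apply (b) to $T=U\times\A^{c-1}$ and the function $\lambda\cdot h$. By Lemma~\ref{kernel}(1), the object $H_M\otimes(h\times\mathrm{id})^*\J'$ has zero $!$-restriction to $\{\lambda\cdot h=0\}$, and hence to $h^{-1}(0)\times\PP^{c-1}$. Now push forward along $\PP^{c-1}$. By proper base change and the projection formula, $H_M\otimes h^*\J_c$ has zero $!$-restriction to $h^{-1}(0)$. The claim follows from Proposition~\ref{criterion}.

\emph{Step 2.} Condition (b) also holds for $M\boxtimes\one$ on $X\times\A^m$, with respect to $C\times0$. Indeed, let $g$ be a function as in (b) for this cone, and consider a point of its domain. If $d_Xg\notin C$ at this point, we apply (b) with $T\times\A^m$ in place of $T$, and then project to $T\times\A^1$. Otherwise the derivative of $g$ along $\A^m$ is non-zero. Then $(\pr_T,g,\pr_X)$ is a smooth morphism to $T\times\A^1\times X$ near the point. In both cases (U1) gives the claim.

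\emph{Step 3.} Let $X\xleftarrow{\varphi}U\xrightarrow{g}Y$ be $C$-transversal, and let $u\in U$. We work near $u$. By (U1) we may assume $Y=\A^c$. Embed $U$ over $X$ into an open subset of $X\times\A^m$, as the zero locus of functions $\psi_1,\dots,\psi_r$ with independent differentials. Extend $g$ to this open subset.

Suppose that $\sum\lambda_id\psi_i+\sum\eta_jdg_j=(\xi,0)$ at $u$, with $\xi\in C$. Restricting to $U$ gives $dg(\eta)=d\varphi(\xi)$. So $\xi=0$ and $\eta=0$, and then $\lambda=0$. By Steps 1 and 2, $M\boxtimes\one$ is ULA over $\A^r\times\A^c$ near $u$. Base change to $0\times\A^c$ shows that $\varphi^*M$ is ULA over $\A^c$ near $u$. This completes the proof of Proposition~\ref{equiv}.\qed

\subsection{}\label{ssfunct}
Condition (b) and (U1) give all the assertions on singular supports in Theorem~\ref{thmA}. The ULA objects with $\SSu\subset C$ form a thick subcategory. It is stable under tensoring with dualizable objects and under morphisms of coefficient systems. For base change we use (b) with arbitrary $T$, and for \'etale pullback we use (d). The unit is ULA for smooth functions, so $\SSu(\one_X)$ lies in the zero section. Finally, let $f\colon X\to Y$ be proper. If $d_Yg$ avoids $f_\circ C$, then $d_X(g\circ f)$ avoids $C$. Hence $\SSu(f_*M)\subset f_\circ C$.

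\section{Construction of the characteristic cycle}\label{sec:cc}

\subsection{}\label{defcc}
Let $M$ be ULA over $S$, and let $C\supset\SSu(M)$ be closed and conical. Let $E$ be any phase, and put $Z:=q^{-1}C$. By Proposition~\ref{equiv}(c), $\delta^!P_E$ is supported on $Z$. Therefore $u_E$ factors \emph{uniquely} through a morphism $\tilde u_E\colon\one_Z\to P_E$. Since $h$ vanishes on $E_\Delta$, we also have the trace map
\[
 \mathrm{tr}_E:=\ev\otimes h^*\rho\colon P_E\longrightarrow\delta_*K_X\otimes h^*0_*\one=\delta_*K_X.
\]
We put
\[
 c_E(M):=\mathrm{tr}_E\circ\tilde u_E\in H^0_Z(E_\Delta,K_X).
\]

\begin{prop*}
There is a unique class $\CC(M)\in H^0_C(T^*X,K_X)$ such that $c_E(M)=q^*\CC(M)$ for every phase $E$.
\end{prop*}
\begin{proof}
Let $\phi\colon E\to E'$ be a morphism of phases. It pulls back $P_{E'}$, $u_{E'}$ and $\mathrm{tr}_{E'}$ to $P_E$, $u_E$ and $\mathrm{tr}_E$. By uniqueness, it pulls back $\tilde u_{E'}$ to $\tilde u_E$. So $\phi^*c_{E'}(M)=c_E(M)$.

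For a complete phase, $q^*$ is bijective on cohomology with supports, by homotopy invariance. Fix a complete phase $E_0$, and define $\CC(M)$ by $q^*\CC(M)=c_{E_0}(M)$. For any $E$, the phase $E\oplus E_0$ is complete, so its class is $q^*\beta$ for some $\beta$. Restriction to $E_0$ gives $\beta=\CC(M)$. Restriction to $E$ then gives the formula.
\end{proof}

For the zero phase, the proposition says that $0^*\CC(M)=\ev\circ\coev\in H^0(X,K_X)$. This is the characteristic class of $M$ studied in \cite{JY1,LZ}.

\subsection{Proof of Theorem \ref{thmA}(4) and (5)}
Choose a complete phase $E$ on all of $Y\times Y$. Its pullback $E'$ along $f\times f$ is a phase on $X$, which need not be complete. We have proper morphisms
\[
 \Phi\colon E'\to E,\qquad f'\colon E'_\Delta=X\times_YE_\Delta\to E_\Delta.
\]
The function on $E'$ is $h\circ\Phi$, and the map to $T^*X$ is $q'=df\circ(\mathrm{id}\times q)$. Put $Z':=q'^{-1}C$ and $Z:=q^{-1}(f_\circ C)$, so that $f'(Z')\subset Z$.

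Write $P_E$ for the object attached to $f_*M$, and $P_{E'}$ for the one attached to $M$. By (U4), proper base change and the projection formula, $P_E\simeq\Phi_*P_{E'}$. Moreover, $u_E$ and $\mathrm{tr}_E$ are the composites
\[
 \one_{E_\Delta}\to\Phi_*\one_{E'_\Delta}\xrightarrow{\Phi_*u_{E'}}\Phi_*P_{E'},\qquad
 \Phi_*P_{E'}\xrightarrow{\Phi_*\mathrm{tr}_{E'}}\delta_*f'_*K_X\to\delta_*K_Y.
\]
By uniqueness, $\tilde u_E$ is the composite of $\one_Z\to\Phi_*\one_{Z'}$ with $\Phi_*\tilde u_{E'}$. Hence $c_E(f_*M)=f'_*c_{E'}(M)$. Proposition~\ref{defcc} and proper base change now give
\[
 q^*\CC(f_*M)=f'_*q'^*\CC(M)=q^*f_!\CC(M).
\]
This proves (4), since $q^*$ is injective. Claim (5) is the case $Y=S$, where $\CC(f_*M)=\ev\circ\coev=\chi(f_*M)$.\qed

\subsection{Proof of Theorem \ref{thmA}(2)}
\'Etale pullback, base change and morphisms of coefficient systems carry $(P_E,u_E,\mathrm{tr}_E)$ to the corresponding data. By uniqueness they also preserve $\tilde u_E$, and so they preserve $\CC$. The class is additive for direct sums, because $\coev$ and $\ev$ involve only the two diagonal summands of $H_{M'\oplus M''}$.

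For an exact triangle $M'\to M\to M''$, with all singular supports in $C$, we use the standard device of filtered objects. The categories $\mathrm{Fun}((\Z,\leq),\D(-))$, with Day convolution, form a coefficient system. Write $A\{m\}$ for the filtered object that equals $A$ in degrees $\geq m$ and zero below. The functor $A\mapsto A\{0\}$ is a fully faithful morphism of coefficient systems. The colimit and the total associated graded are morphisms of coefficient systems, and both are left inverse to it.

The filtered object $\widetilde M:=(\cdots\to0\to M'\to M=M=\cdots)$ is an extension of $M''\{1\}$ by $M'\{0\}$, and $\one\{1\}$ is invertible. So $\widetilde M$ is ULA and $\SSu(\widetilde M)\subset C$. Its class lies in
\[
 \Hom(\one_C\{0\},K_X\{0\})=H^0_C(T^*X,K_X).
\]
Both left inverses act as the identity on this group. They send $\CC(\widetilde M)$ to $\CC(M)$ and to $\CC(M'\oplus M'')$ respectively. Hence these two classes are equal.\qed

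\subsection{Proof of Theorem \ref{thmA}(3)}
We have $P_E(L\otimes M,L\otimes M)=P_E\otimes(L^\vee\boxtimes L)$. Its unit is the coevaluation of $L$ followed by $u_E\otimes\mathrm{id}$. Its trace is $\mathrm{tr}_E\otimes\mathrm{id}$ followed by the evaluation of $L$. The first assertion follows.

For the second, we may assume $X=\A^n$, by \'etale pullback. Put $v:=y-x$, and take the phase with $E=X\times\A^n_v\times\A^n_\xi$ and $h=\xi\cdot v$. Then $P_E=h^*\J\langle n\rangle$. Put
\[
 L_1:=\{\xi=0\},\qquad L_2:=\{v=0\}=T^*X,\qquad o:=L_1\cap L_2,
\]
and let $\Gamma_c$ be the $!$-pushforward to $X$. A morphism $\one_o\to\one_{L_i}\langle n\rangle$ is a Thom class if and only if $\Gamma_c$ makes it an isomorphism. The restriction maps
\[
 r_i\colon\Gamma_c(P_E)\longrightarrow\Gamma_c(\one_{L_i})\langle n\rangle\otimes\mathcal{A}
\]
are $\mathcal{A}$-linear. They are isomorphisms. Indeed, where $\xi\neq0$, the function $h$ is locally a coordinate on $\A^n_v$, and $a_!\J=0$; the same holds with $v$ and $\xi$ exchanged.

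The restriction of $\tilde u_E$ to $L_1$ equals that of $u_E$. It is the coevaluation of $\one_X$, which is a Thom class, tensored with the unit of $\mathcal{A}$. Using $r_1$, we see that $\Gamma_c(\tilde u_E)$ exhibits $\Gamma_c(P_E)$ as a free $\mathcal{A}$-module of rank one. Using $r_2$, we obtain an $\mathcal{A}$-linear isomorphism $\mathcal{A}\simeq\Gamma_c(\one_{L_2})\langle n\rangle\otimes\mathcal{A}$. Its extension of scalars along $\rho$ is $\Gamma_c(\CC(\one_X))$, which is therefore an isomorphism.\qed

\section{The dimension bound and the comparison with Saito's cycle}\label{sec:dim}

In this section we are in the geometric case. By Lemma~\ref{generic}, constructible objects are ULA over $k$. The remaining assertions of Theorem~\ref{thmB} are local, so we assume that $X$ is a smooth connected closed subscheme of some $\A^N$.

\subsection{}\label{count}
Let $V$ be the affine space of polynomials of degree at most $3$ on $\A^N$, and let $v$ be its dimension. For distinct geometric points $x,y$ of $X$, the map $V\to\mathcal{O}_X/\mathfrak{m}_x^2\oplus\mathcal{O}_X/\mathfrak{m}_y^2$ is surjective. Consider
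\[
 \theta\colon X\times V\to T^*X,\quad(x,g)\mapsto dg_x,\qquad
 \gamma\colon X\times V\to\A^1\times V,\quad(x,g)\mapsto(g(x),g).
\]
The map $\theta$ is a surjection of vector bundles. The next lemma is a variant of Beilinson's argument with the Veronese embedding.

\begin{lem*}
Let $C\subset T^*X$ be an irreducible closed subset of dimension $d$, and put $\widetilde C:=\theta^{-1}C$. If $d\geq n$, then $\widetilde C\to V$ is dominant. If $d\geq n+1$, then $\gamma\colon\widetilde C\to\A^1\times V$ is dominant.
\end{lem*}
\begin{proof}
We may assume that $k$ is algebraically closed. Let $B$ be the target in question, and let $b$ be its dimension. The set $\widetilde C$ is irreducible of dimension $\tilde d=d-n+v\geq b$. If it does not dominate $B$, then
\[
 \dim(\widetilde C\times_B\widetilde C)>2\tilde d-b\geq\tilde d.
\]
The part of this fibre product where $x=y$ has dimension $\tilde d$. The part where $x\neq y$ maps to $C\times C$. By the surjectivity above, its fibres have dimension $v-2n-(b-v)$. So this part has dimension at most $2d+2v-2n-b=2\tilde d-b$. This is a contradiction.
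\end{proof}

\subsection{Proof of Theorem \ref{thmB}(1)}
By Lemma~\ref{generic}, there is a dense open subset $B^\circ\subset\A^1\times V$ over which $M\boxtimes\one$ is ULA with respect to $\gamma$. Consider the complete phase $E=X\times X\times V$ with $h(x,y,g)=g(y)-g(x)$. For this phase, $q=\theta$.

Put $T:=X\times V$, with coordinates $(x,g)$. The morphism $(\pr_T,h)\colon E\to T\times\A^1$ is the base change of $\gamma$ along $(x,g,s)\mapsto(g(x)+s,g)$. So the pullback of $M$ from the second factor is ULA over $T\times\A^1$ near every point $(x,x,g)$ with $\gamma(x,g)\in B^\circ$. By Lemma~\ref{kernel}(1), $\mu_E(M,M)$ vanishes on $\gamma^{-1}B^\circ$.

By Lemma~\ref{supp}, the support of $\mu_E(M,M)$ is $\theta^{-1}\SSu(M)$. Thus this set does not dominate $\A^1\times V$. Lemma~\ref{count} gives $\dim\SSu(M)\leq n$.\qed

\subsection{}\label{milnor}
For the comparison, we describe the intersection of $\CC(M)$ with a section $dg$. Let $C\supset\SSu(M)$, let $g\colon X\to\A^1$ be a function, and put $Z:=(dg)^{-1}C$ and $h_g:=g(y)-g(x)$. By Proposition~\ref{equiv}(b) and Lemma~\ref{kernel}(1), the object $\delta^!(H_M\otimes h_g^*\J)$ is supported on $Z$. So the coevaluation induces a unique morphism $\one_Z\to H_M\otimes h_g^*\J$. Composing it with $\ev$ gives a class
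\[
 \tilde c(M,g)\in H^0_Z(X,K_X\otimes\mathcal{A}).
\]
Consider the phase $\mathcal{O}\to I$ sending $1$ to $h_g$. Pulling back Proposition~\ref{defcc} along the section $1$ gives
\begin{equation}\label{local}
 (dg)^*\CC(M)=\rho\bigl(\tilde c(M,g)\bigr)\quad\text{in }H^0_Z(X,K_X).
\end{equation}
This holds in every coefficient system.

Now let $k$ be algebraically closed of characteristic $p>0$. Let $F$ be a constructible \'etale complex of finite Tor-dimension over $\Lambda=\Z/\ell^r$, and let $Z=\{x\}$ be a closed point. The $!$-restriction of $H_F\otimes h_g^*\J$ to $X\times_{\A^1}X$ is the cone of \eqref{purity}, and $K_X\otimes\mathcal{A}$ is the object denoted by $\mathcal{K}_{X/\A^1/k}$ in \cite{YZ}. Thus $\tilde c(F,g)$ is the non-acyclicity class of \cite{YZ}. The map $\Lambda=H^0_x(X,K_X)\to H^0_x(X,K_X\otimes\mathcal{A})$ is bijective, with inverse $\rho$. We use two results on the vanishing cycles $\phi_x(F,g)$.
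\begin{itemize}
\item The cohomological Milnor formula of \cite{YZ}: the non-acyclicity class equals $-\mathrm{dimtot}\,\phi_x(F,g)$ in $\Lambda$.
\item The Milnor formula of \cite[Theorem~5.9]{Sa1}: the integer $-\mathrm{dimtot}\,\phi_x(F,g)$ is the intersection number at $x$ of Saito's cycle of $F$ with $dg$.
\end{itemize}
Here the total dimension, and hence Saito's cycle, depends only on $F\otimes^{L}_\Lambda\mathbb{F}_\ell$.

\subsection{Proof of Theorem \ref{thmB}(2)}
The \'etale realization modulo $\ell^r$ is a morphism of coefficient systems. It sends $M$ to a constructible complex $F_r$ of finite Tor-dimension \cite{CD2}. So $\SSu(F_r)\subset C:=\SSu(M)$. By Theorem~\ref{thmA}(1), $\SSu(F_r)$ is Beilinson's singular support. Let $\CC^{\mathrm{S}}$ be Saito's cycle of $F=F_1$.

Let $g$ be a function, and let $x$ be an isolated point of $(dg)^{-1}C$. Apply Theorem~\ref{thmA}(2) and \S\ref{milnor} in a neighbourhood of $x$. We find that the intersection numbers $(\CC(M),dg)_x$ and $(\CC^{\mathrm{S}},dg)_x$ are congruent modulo $\ell^r$ for every $r$. So they are equal in $\Z[1/p]$.

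Let $C_a$ be an $n$-dimensional component of $C$. By Lemma~\ref{count}, $\theta^{-1}C_a$ dominates $V$. The set $\theta^{-1}C$ has dimension $v$, and the preimages of the intersections of distinct components have smaller dimension. So for general $g\in V$, the section $dg$ meets $C_a$ at an isolated point that lies on no other component. The intersection number of $C_a$ with $dg$ at this point is positive. Hence $C_a$ has the same multiplicity in $\CC(M)$ and in $\CC^{\mathrm{S}}$.\qed

\section{Components of small dimension}\label{sec:small}

We remain in the geometric case. Note that dualizable objects are constructible, since the unit is compact.

\subsection{}\label{bump}
A locally constant sheaf on a connected scheme is zero if one of its stalks is zero. Small components arise when this fails for dualizable motives.

\begin{prop*}
Let $P\in\D(\PP^1_k)$ be a non-zero dualizable object whose fibre at $\infty$ is zero. Then there is a constructible $M\in\D(\A^2_k)$ such that $\SSu(M)$ has an irreducible component of dimension one.
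\end{prop*}
\begin{proof}
Let $a,b$ be the coordinates of $\A^2$. Let $f\colon Y\to\A^2$ be the blow-up of the ideal $(a^2,b)$, and let $r=b/a^2\colon Y\to\PP^1$. The complement of $r^{-1}(\infty)$ is an affine plane with coordinates $(a,x)$, on which $f(a,x)=(a,a^2x)$. Put
\[
 Q:=r^*(P^\vee\otimes P),\qquad M:=f_*Q.
\]
Let $\Sigma\subset T^*_0\A^2$ be the line spanned by $db$, and let $C$ be the union of $\Sigma$ and the zero section.

We check condition (b) of Proposition~\ref{equiv} for $C$. Let $g$ be a function as in (b), with partial derivative $\alpha\,da+\beta\,db$. Outside $r^{-1}(\infty)$, the partial derivative of $g\circ f$ is
\[
 (\alpha+2\beta ax)\,da+\beta a^2\,dx.
\]
It vanishes only if $\alpha=\beta=0$ or $a=\alpha=0$. Both cases are excluded, since the derivative of $g$ avoids $C$. So the morphism to $T\times\A^1$ defined by $g\circ f$ is smooth outside $r^{-1}(\infty)$. The dualizable object $Q$ vanishes on $r^{-1}(\infty)$, so it is ULA by Lemma~\ref{kill}. Then $M$ is ULA by proper pushforward. Hence $\SSu(M)\subset C$.

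The preimage of the punctured line $\{a=0,\ b\neq0\}$ lies in $r^{-1}(\infty)$, so $M$ vanishes on it. The fibre $M_0$ at the origin is the cohomology of $P^\vee\otimes P$ on $\PP^1$. It is non-zero, since $\Hom(\one,M_0)=\mathrm{End}(P)$. By Lemma~\ref{kernel}(2), the restriction of $M$ to the line $\{a=0\}$ is not dualizable. So $M$ is not dualizable.

If $\SSu(M)$ were contained in the zero section, the pair $(\mathrm{id},\mathrm{id})$ would be transversal, and $M$ would be dualizable. Therefore $\Sigma\subset\SSu(M)$, and $\Sigma$ is an irreducible component.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}(1)}
Let $\Gamma$ be an elliptic curve, and let $\nu\colon\Gamma'\to\Gamma$ be a connected \'etale double cover. The motivic cohomology in weight zero of a smooth connected scheme is $\mathbb{F}_2$, placed in degree zero. The composite of the unit and the trace
\[
 \one\longrightarrow\nu_*\one\longrightarrow\one
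\]
is $2=0$ in $\DM(\Gamma,\mathbb{F}_2)$. Let $P_0$ be the total cofibre of this sequence; it is a Koszul object as in \cite{BG}.

The object $P_0$ is dualizable. At a closed point the cover splits and the sequence is split exact, so all closed fibres of $P_0$ vanish. On the other hand, the graded vector space $\bigoplus_i\Hom(\one,P_0[i])$ has Euler characteristic $1-1+1=1$, so it is non-zero.

Let $\pi\colon\Gamma\to\PP^1$ be a double cover, and put $P:=\pi_*P_0$. By Lemma~\ref{kill}, $P_0$ is ULA over $\PP^1$. So $P$ is dualizable. It has non-zero cohomology, and its fibre at $\infty$ vanishes. Proposition~\ref{bump} applies.\qed

\subsection{Proof of Theorem \ref{thmC}(2)}
We use rational coefficients. Let $P$ be a dualizable motive on a smooth connected curve $\Gamma^\circ$ over $\overline{\Q}$. Suppose that $P_{z_0}=0$ and $P_{z_1}\neq0$ for two closed points $z_0,z_1$. By Proposition~\ref{bump}, it suffices to construct a non-zero dualizable object on $\PP^1_K$ that vanishes at $\infty$. We remove the singularities of $P$ in three steps. We use twice that a dualizable object $A$ with $A\otimes A=0$ is zero, being a retract of $A\otimes A^\vee\otimes A$.

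\emph{Step 1: two singular points.} Let $j\colon\Gamma^\circ\hookrightarrow\Gamma$ be the smooth compactification. Choose a non-constant function on $\Gamma$ whose only pole is $z_0$. By Belyi's argument \cite{Bel}, for any finite subset of $\overline{\Q}$ there is a non-constant polynomial that maps this subset, and its own critical points, into $\{0,1\}$. Composing the two, we obtain $\beta\colon\Gamma\to\PP^1$ with the following properties:
\begin{itemize}
\item $\beta$ is \'etale over $\PP^1\setminus\{0,1,\infty\}$, and $\beta^{-1}(\infty)=\{z_0\}$;
\item $\beta$ maps $\Gamma\setminus\Gamma^\circ$ and $z_1$ into $\{0,1\}$.
\end{itemize}
Replacing $\beta$ by $1-\beta$ if necessary, we may assume $\beta(z_1)=1$. Put $P_1:=\beta_*j_!P$. By Lemma~\ref{kill} and (U1), $P_1$ is dualizable outside $\{0,1\}$. It vanishes at $\infty$.

\emph{Step 2: one singular point.} Write $P_1(\varphi(t))$ for the pullback along a map $\varphi$, and put $P_2:=P_1(t)\otimes P_1(1/t)$. Near each of $0$ and $\infty$, one factor is dualizable and vanishes at the point. By Lemma~\ref{kill}, $P_2$ is dualizable outside $1$. It vanishes at $\infty$.

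We claim that $P_2$ does not vanish on any dense open subset. It is the pushforward of $Q:=j_!P\boxtimes j_!P$ from the fibre product $\Gamma_2$ of $\beta$ and $1/\beta$. This curve is finite, flat and generically \'etale over $\PP^1$. For a finite \'etale map $\nu$, every object $A$ is a summand of $\nu^*\nu_*A$. So if $P_2$ vanishes on a dense open subset, then so does $Q$. But $Q$ is dualizable near $(z_1,z_1)\in\Gamma_2$. Lemma~\ref{kernel}(3), applied on the normalization of $\Gamma_2$, then gives $P_{z_1}\otimes P_{z_1}=0$. This is impossible, and the claim follows.

\emph{Step 3: no singular point.} Put $P_3:=P_2(t+1)$. It is dualizable outside $0$, it vanishes at $\infty$, and it is non-zero on $\Gm$. On $\PP^1_K$, put
\[
 P_4:=P_3(t)\otimes P_3(\lambda/t).
\]
By Lemma~\ref{kill}, $P_4$ is dualizable everywhere, and it vanishes at $\infty$. The map $(t,\lambda/t)$ identifies the generic point of $\PP^1_K$ with that of $\Gm^2$ over $\overline{\Q}$. Suppose that $P_4=0$. By continuity, $P_3\boxtimes P_3$ vanishes on a dense open subset of $\Gm^2$. By Lemma~\ref{kernel}(3), it vanishes on all of $\Gm^2$. Restriction to the diagonal gives $P_3\otimes P_3=0$ on $\Gm$, a contradiction. So $P_4$ is the required object, and the first assertion is proved.

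The second assertion follows by deformation to the Fermat hypersurface, an idea due to Ayoub \cite{Ay2}. Join the given hypersurface to the Fermat hypersurface of the same degree by a pencil. Over the connected curve where the pencil is smooth, the relative motive is dualizable. The powers of the hyperplane class split it into a sum of Tate motives and a primitive part $N$.

The motive of the Fermat hypersurface is finite-dimensional, by the inductive description in \cite{SK} and by \cite{Ki}. Its primitive part has cohomology in a single degree. So some exterior or symmetric power of $N$ vanishes at the Fermat fibre \cite{Ki}. By the first assertion, the same power vanishes at every closed point. Hence the motive of the given hypersurface is finite-dimensional.\qed

\end{document}
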